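\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}
\title{Infinite cascades of modulational instability in a layered Kerr medium: Sharp Growth and Unbounded Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a single smooth field in a layered Kerr medium can pass through infinitely many modulational instability bands. The result concerns the full nonlinear Schr\"odinger equation. It holds for every nonuniform periodic stack with nonzero mean nonlinearity and for all but countably many transverse periods. Such cascades start arbitrarily close to every plane wave, even a linearly stable one. In one transverse dimension their kinetic energy is bounded, while every Sobolev norm of order $s>1$ reaches size $t^{(s-1)/2-o(1)}$ at a sequence of propagation distances $t$. We show that this exponent is optimal at bounded kinetic energy. In two transverse dimensions the kinetic energy itself is unbounded, although the intensity converges uniformly to a constant. Neither behavior is possible in a uniform medium.
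\end{abstract}

\maketitle

{\it Introduction}. Modulational instability (MI) transfers power from a plane wave to its sidebands. A uniform focusing Kerr medium amplifies only the wavenumbers below a cutoff. Periodic variation along the evolution variable opens further bands, as is known for optical fibers \cite{fibers} and Bose-Einstein condensates \cite{staliunas}. Centurion {\it et al.} \cite{centurion} observed a second and a third band in a stack of glass and air, and located them with a linear Kronig-Penney analysis.

Much less is known about the nonlinear stage. Conforti {\it et al.} \cite{conforti} treated a single band by three-wave truncation and averaging. They found a separatrix on which the sidebands grow once and then decay, and confirmed it numerically. Amplitude equations have also been derived for crossed standing waves in driven condensates \cite{fujii}. Such reductions do not decide whether the bands can drive one solution to arbitrarily fine scales. Unbounded resonant growth has been found for other drives, namely a modulated harmonic trap \cite{garcia} and, numerically, a nonlinearity made of delta kicks \cite{guarneri}.

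For the autonomous nonlinear Schr\"odinger (NLS) equation, the existence of solutions with unbounded Sobolev norms is a problem of Bourgain \cite{bourgain}. Arbitrarily large finite growth on the two-dimensional torus was obtained in \cite{ckstt}, and unbounded orbits for modified nonlinearities in \cite{hani}. Chen recently constructed infinite cascades for the defocusing cubic equation on that torus, also near plane waves \cite{chen1}, and announced smooth ones with the sharp exponent $s-1$ \cite{chen2}. Two obstructions are intrinsic to a uniform medium. In one dimension, integrability bounds all Sobolev norms of a smooth solution \cite{zs}. In any dimension, energy conservation bounds the kinetic energy of a bounded field.

In this Letter, we prove that layering removes both obstructions. We pass from the linear bands of \cite{centurion} to exact nonlinear solutions that excite infinitely many of them in turn. Neither the intensity nor the contrast between the layers needs to be small. The separatrix picture of a single band is due to \cite{conforti}. The strategy of adding one transfer at a time, while restoring the exponentially decaying earlier motion on a half-line, appears in \cite{chen1,chen2}. The new ingredients are exact pulses in high bands whose seeds are smaller than any prescribed inverse power of the wavenumber, and synchronized pulses on rings of wave vectors that carry arbitrarily large kinetic energy.

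{\it Physical Setup}. We use the lossless model underlying the band calculation of \cite{centurion},
\begin{equation}
i\,\partial_\zeta u=-\tfrac12 D(\zeta)\nabla_\perp^2u-N(\zeta)|u|^2u ,
\end{equation}
where $D>0$ and $N$ are real, periodic, and piecewise constant. A cell may contain any finite number of layers, and $N$ may have either sign. The field has period $2\pi/\kappa$ in each of $d=1$ or $2$ transverse directions. We multiply the transverse coordinates by $\kappa$ and measure distance by $t=(\kappa^2/2)\int_0^\zeta D$. This gives
\begin{equation}
iu_t+\Delta u+g(t)|u|^2u=0,\qquad g=\frac{2N}{\kappa^2D},\qquad x\in\T^d=(\mathbb R/2\pi\Z)^d .
\label{nls}
\end{equation}
Let $\tau$ be the period of $g$, and put $G(t)=\int_0^tg$. We place the origin at an interface. The nonzero jumps $J_\nu$ of $g$ in one cell occur at $0<\tau_1<\dots<\tau_\ell=\tau$. We assume the following.

\smallskip
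(H1) The function $g$ is not constant, and $G(\tau)\neq0$.

(H2) No integer combination of $\tau_1,\dots,\tau_\ell$ is a nonzero integer multiple of $\pi$.
\smallskip

Glass--air stacks satisfy (H1). Since each $\tau_\nu$ is proportional to $\kappa^2$, (H2) excludes only countably many $\kappa$ for a given stack. Some such condition is necessary: a linear gap whose length in $t$ is the Talbot length $2\pi$ acts as the identity, and the stack is then equivalent to solid glass.

We write $\av{\cdot}$ for the transverse average, $u_j$ for Fourier coefficients, and
\[
\|u\|_{H^s}^2=\sum_j(1+|j|^2)^s|u_j|^2,\qquad \|u\|_a=\sum_je^{a|j|}|u_j|\quad(a\ge0).
\]
The kinetic energy is $\av{|\nabla u|^2}$. We will use $\|uv\|_a\le\|u\|_a\|v\|_a$ and, for $k\geq1$, $\|u\|_{H^s}\le C_sk^s\|u\|_{1/k}$.

{\it Theoretical Setup}. The mean intensity $P=\av{|u|^2}$ is conserved. As in \cite{fgl}, we eliminate the pump by writing
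\[
u=e^{i\phi(t)}(A+w),\qquad \av{w}=0,\qquad A=(P-\av{|w|^2})^{1/2}.
\]
Then Eq.~(\ref{nls}) is equivalent to $\dot\phi=gA^{-1}\re\av{|A+w|^2(A+w)}$ together with the closed Hamiltonian equation
\begin{equation}
w_t=i\Delta w+ig(t)\,\partial_{\bar w}Q(w),\qquad Q=\tfrac12\av{|A+w|^4}.
\label{red}
\end{equation}
The gradient is taken among functions of mean zero. Expansion gives
\begin{align}
Q&=\tfrac12P^2+P\av{|w|^2}+P\,\re\av{w^2}+2\sqrt P\,\re\av{|w|^2w}+Q_4+O(\|w\|_0^5),\nonumber\\
Q_4&=\tfrac12\av{|w|^4}-\tfrac32\av{|w|^2}^2-\av{|w|^2}\,\re\av{w^2}.
\label{Q}
\end{align}
Throughout, $w$ is even if $d=1$ and invariant under quarter turns if $d=2$. Equation (\ref{red}) preserves these symmetries. It also preserves the property that all wave vectors lie in a sublattice $K\Z^d$.

Put $T=2\tau$ and $\Gamma=G(T)$, and let $F$ be the map $w(0)\mapsto w(T)$. An {\it orbit} is a sequence with $w(n+1)=F(w(n))$ for $n\ge0$. The gradient in Eq.~(\ref{red}) is a power series in the $w_j$ and $\bar w_j$. It converges absolutely in $\|\cdot\|_a$ on a small ball, with a majorant independent of $a$, and $e^{it\Delta}$ is an isometry. Picard iteration therefore shows that $F$ and $F^{-1}$ are analytic and Lipschitz on a ball $\|w\|_a\le\delta_0$, with radius and bounds independent of $a$. They fix $0$ and preserve the symplectic form $\omega(v,v')=\im\av{\bar vv'}$.

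The linear part $L=DF(0)$ acts on each Fourier coefficient $c=w_j$ by a real-linear map $L_k$, where $k=|j|$. This map is obtained from $i\dot c=(k^2-gP)c-gP\bar c$. For large $k$, set $\rho=(1-2gP/k^2)^{1/4}$ and $\tilde c=\rho\,\re c+i\rho^{-1}\im c$. Inside a layer, $\tilde c$ is proportional to $e^{-i\theta_k(t)}$, where
\begin{equation}
\theta_k(t)=\int_0^t(k^4-2k^2gP)^{1/2}dt'=k^2t-PG(t)+O(k^{-2}),\qquad 0\le t\le T.
\label{theta}
\end{equation}
At an interface, $c$ is continuous, so $\tilde c$ changes by $-(PJ_\nu/2k^2)\bar{\tilde c}+O(k^{-4}|c|)$. Multiplying these transfer maps gives
\begin{equation}
L_k=e^{i(P\Gamma-k^2T)}+O(k^{-2}).
\label{L0}
\end{equation}
The strength of a band is measured by
\[
S_k=\sum_{\nu=1}^\ell J_\nu e^{2i\theta_k(\tau_\nu)},\qquad\text{and we put}\qquad S_*=\tfrac12\Big(\sum_\nu J_\nu^2\Big)^{1/2}.
\]
We call $k$ {\it tuned} if $k^2>2P\max g$, $\mathrm{dist}(\theta_k(\tau),\pi\Z)<k^{-3}$, and $|S_k|>S_*$. For tuned $k$, the two cells contribute equally to leading order, and the same product is
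\begin{equation}
L_kc=c+\mu_kk^{-2}\bar c+O(k^{-3}|c|),\qquad \mu_k=-PS_k .
\label{L1}
\end{equation}
Returning from $\tilde c$ to $c$ costs only $O(k^{-4})$ here, because the product and the change of variable are both within $O(k^{-2})$ of the identity. Thus a large tuned wavenumber lies near the center of an open MI band.

{\it Results}. Our main result is the following.

\smallskip
{\bf Theorem.} {\it Assume (H1) and (H2). There is a residual set $\mathcal P\subset(0,\infty)$ with the following property. Let $P\in\mathcal P$, $d\in\{1,2\}$, $r\ge1$, and $\varepsilon>0$. Then Eq.~(\ref{nls}) has a solution for all $t\ge0$, smooth in $x$, such that $\|u(0)-\sqrt P\|_{H^r}<\varepsilon$ and the following hold.

(a) The quantity $\sup_x\big||u(t,x)|^2-P\big|$ is always less than $\varepsilon$ and tends to $0$ as $t\to\infty$.

(b) There are distances $t_m\to\infty$ such that, for every $s>1$ and some $c_s>0$,
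\begin{equation}
\|u(t_m)\|_{H^s}\ge c_s\big(\sqrt{t_m}/\log t_m\big)^{s-1}.
\label{lower}
\end{equation}

(c) If $d=1$, the kinetic energy is bounded and
\begin{equation}
\limsup_{t\to\infty}\frac{\log\|u(t)\|_{H^s}}{\log t}=\frac{s-1}{2}\qquad\text{for every }s>1 .
\label{sharp}
\end{equation}
Every smooth solution on $\T$ with bounded kinetic energy satisfies $\|u(t)\|_{H^s}\le C(1+t)^{(s-1)/2}$.

(d) If $d=2$, then $\av{|\nabla u(t_m)|^2}\to\infty$.}
\smallskip

Since $\mathcal P$ is dense, such solutions start in every $C^\infty$ neighborhood of every plane wave, whether or not that wave is linearly stable.

In the proof, Step 1 selects $\mathcal P$, and Steps 2--5 construct an exact pulse in one high band. Steps 6 and 7 join infinitely many pulses, and Step 8 gives the upper bound.

\smallskip
{\bf 1. Infinitely many tuned rings.} Let $M\ge1$ be an integer, with $M=1$ if $d=1$, and put $\varrho^2=5^{M-1}$. By Jacobi's two-square formula, the circle of radius $\varrho$ contains exactly $4M$ points of $\Z^2$. We consider wavenumbers $k=K\varrho$ with $K$ a positive integer.

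For fixed $M$ and $K_0$, the set of $P$ for which some $k$ with $K>K_0$ is tuned is open. To see that it is dense, fix $P_0>0$ and put $y_n=(P_0G(\tau)+n\pi)/\tau$. The numbers $\tau_\nu/\tau$ are distinct modulo $1$, so the mean over $n\in\Z$ of
\[
\Big|\sum_\nu J_\nu e^{2i[y_n\tau_\nu-P_0G(\tau_\nu)]}\Big|^2
\]
equals $\sum J_\nu^2=4S_*^2$. Choose $n$ for which this quantity exceeds $S_*^2$.

By (H2), every nonzero integer combination of the $\tau_\nu$ is an irrational multiple of $\pi$. Weyl's criterion and his theorem on quadratic sequences \cite{weyl} then show that $K^2\varrho^2(\tau_1,\dots,\tau_\ell)$ is equidistributed modulo $\pi$ in the closure of the line $\mathbb R(\tau_1,\dots,\tau_\ell)$. Hence there is a sequence $k\to\infty$ along which $k^2\tau_\nu\to y_n\tau_\nu$ modulo $\pi$ for all $\nu$.

Along this sequence, Eq.~(\ref{theta}) shows that $\theta_k(\tau)$, minus a multiple of $\pi$ independent of $P$, converges locally uniformly to $(P_0-P)G(\tau)$. Since $G(\tau)\ne0$, the intermediate value theorem gives $P_k\to P_0$ with $\theta_k(\tau)\in\pi\Z$. At $P=P_k$ we also have $|S_k|>S_*$ for large $k$. This proves density.

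Let $\mathcal P$ consist of the $P$ that lie in all these open dense sets and for which $P\Gamma/\pi$ is irrational. Fix $P\in\mathcal P$ and put $\sigma=PS_*/2$. In Steps 2--6, $M$ is fixed and $k\to\infty$ through tuned values. We pass to a subsequence on which $\mu_k\to\mu$, so that $|\mu|\ge2\sigma$. Constants may depend on $M$, but never on $k$. In Steps 2--5, all wave vectors lie in $K\Z^d$, and $\|\cdot\|$ means $\|\cdot\|_{1/k}$.

\smallskip
{\bf 2. Averaging over two cells.} With $v=e^{-it\Delta}w$, Eq.~(\ref{red}) becomes
\[
v_t=ig(t)\sum_{l\in\Z}e^{ilK^2t}\cV_l(v),
\]
where $\cV_l$ collects the monomials with phase mismatch $lK^2$. The majorant series bounds both $\sum_l\|\cV_l(v)\|$ and $\sum_l\|D\cV_l(v)v_t\|$ on a fixed ball. Integrating by parts in each layer shows that the terms with $l\neq0$ contribute $O(k^{-2})$ to the integral equation. Let $\Psi^t$ be the flow of $v_t=i\cV_0(v)$, which commutes with $e^{it'\Delta}$ for all $t'$. Gronwall's inequality yields
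\begin{equation}
F=F_0+O(k^{-2}),\qquad F_0=e^{iT\Delta}\Psi^{\Gamma}.
\label{avg}
\end{equation}
The argument also works with $v$ and $\bar v$ as independent complex variables. By Cauchy's estimates, Eq.~(\ref{avg}) therefore holds for derivatives of each fixed order on a smaller ball.

From Eq.~(\ref{Q}), $\cV_0(v)=Pv+\sqrt P\,(B_1+2B_2)+O(\|v\|^3)$, where
\[
B_1(v)=\sum_{j\cdot j'=0}v_jv_{j'}e^{i(j+j')\cdot x},\qquad
B_2(v)=\sum_{j\ne j',\ (j-j')\cdot j'=0}v_j\bar v_{j'}e^{i(j-j')\cdot x}.
\]
Both sums have norm at most $\|v\|^2$, and both vanish if $d=1$. The near-identity map
\[
\Theta(v)=v+P^{-1/2}\,[2B_2(v)-B_1(v)]
\]
commutes with $e^{iT\Delta}$. Along $\Psi^t$, direct differentiation gives $\frac{d}{dt}\Theta(v)=iP\,\Theta(v)+O(\|v\|^3)$. Hence $\tilde F=\Theta\circ F\circ\Theta^{-1}$ satisfies
\begin{equation}
D\tilde F(v)=e^{iT\Delta+iP\Gamma}+O(k^{-2}+\|v\|^2).
\label{iso}
\end{equation}
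The leading operator is an isometry. This will control errors over many cells.

\smallskip
{\bf 3. Reduction to the ring, to any order.} If $d=1$, put $\psi_1=\sqrt2\cos kx$. If $d=2$, the ring $|j|=k$ in $K\Z^2$ consists of $M$ quadruples $\pm j_\alpha,\pm j_\alpha^\perp$, and we put $\psi_\alpha=\cos(j_\alpha\cdot x)+\cos(j_\alpha^\perp\cdot x)$. These functions are orthonormal. We identify $c\in\mathbb C^M$ with $v_c=\sum c_\alpha\psi_\alpha$ and write $\Pi$ for the projection onto the ring.

Fix an integer $q\ge4$. We seek an embedding $\iota(c)=v_c+h(c)$, where $h$ is a polynomial in $c,\bar c$ with terms of degrees $2$ to $q$ and $\Pi h=0$, such that
\begin{equation}
F(\iota(c))=\iota(f(c))+O(|c|^{q+1})
\label{inv}
\end{equation}
with $f=\Pi F\circ\iota$. At degree $n$, this prescribes $Lh_n(c)-h_n(L_kc)$ in terms of lower degrees. Only wave vectors $j=Kj'$ with $|j'|\le n\varrho$ and $|j'|\neq\varrho$ occur.

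By Eqs.~(\ref{L0}) and (\ref{L1}), the operator to be inverted at such a $j$ is $\beta_j-1+O(k^{-2})$, where $\beta_j=e^{i(P\Gamma-|j|^2T)}$. Tuning gives $e^{ik^2T}\to e^{iP\Gamma}$, and so
\[
\beta_j^{\varrho^2}\longrightarrow e^{i(\varrho^2-|j'|^2)P\Gamma}\ne1 .
\]
Thus $\beta_j$ stays away from $1$. The polynomial $h$ exists, is unique, and has coefficients bounded uniformly in $k$. Its wave vectors have length at most $qk$, so Eq.~(\ref{inv}) holds uniformly in $\|\cdot\|$.

By Eq.~(\ref{avg}), the quadratic and cubic terms of $f$ can be computed from $F_0$ with error $O(k^{-2})$. On the ring $B_2(v_c)=0$, and $B_1(v_c)$ is supported on $|j|^2=2k^2$. Hence $h_2=P^{-1/2}B_1(v_c)$ for both $\Psi^t$ and $F_0$, and the reduced flow has no quadratic term. Inserting $h_2$ into $2\sqrt PB_2$ returns to the ring the cubic term
\[
2\Pi[\bar v_cB_1(v_c)]=\partial_{\bar c}\av{|B_1(v_c)|^2}.
\]
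The last term of $Q_4$ is not phase matched. The reduced flow is therefore $\dot c=iPc+i\partial_{\bar c}Q_{\rm eff}+O(|c|^4)$, with
\[
Q_{\rm eff}=\tfrac12\av{|v_c|^4}-\tfrac32|c|^4+\av{|B_1(v_c)|^2}.
\]
Four vectors on a circle sum to zero only if they form two opposite pairs. Counting these gives
\[
\av{|v_c|^4}=2|c|^4+\Big|\sum c_\alpha^2\Big|^2-\frac{3}{2d}\sum|c_\alpha|^4 .
\]
For $d=2$ we have $B_1(v_c)=2\sum c_\alpha^2\cos(j_\alpha\cdot x)\cos(j_\alpha^\perp\cdot x)$, whose mean square is $\sum|c_\alpha|^4$. It follows that
\begin{equation}
Q_{\rm eff}=\lambda\sum_\alpha|c_\alpha|^4-2\sum_{\alpha<\alpha'}(\im\bar c_\alpha c_{\alpha'})^2,\qquad
\lambda=\begin{cases}-3/4,&d=1,\\ 5/8,&d=2.\end{cases}
\label{Qeff}
\end{equation}
The first homogeneous parts of $f$ are thus
\begin{equation}
f_1=L_k,\qquad f_2=O(k^{-2}),\qquad f_3=i\Gamma\partial_{\bar c}Q_{\rm eff}+O(k^{-2}).
\label{jets}
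\end{equation}

We next interpolate $f$ by a Hamiltonian flow, following a classical procedure \cite{moser}. The closed form $\iota^*\omega$ equals the standard form on $\mathbb C^M$ up to $O(|c|^2)$. Moser's proof of Darboux's theorem gives a change of variable $c\mapsto c+O(|c|^3)$, analytic with bounds uniform in $k$, that makes it standard. We keep the names $\iota$ and $f$ after this change. Equation (\ref{inv}) persists, and so does Eq.~(\ref{jets}), because $L_k=1+O(k^{-2})$. Since $F$ is symplectic, Eq.~(\ref{inv}) shows that $f$ preserves the standard form up to $O(|c|^q)$.

There is then a real polynomial $\cH=\cH_2+\dots+\cH_{q+1}$, with uniformly bounded coefficients, such that the time-one map of $i\dot c=\partial_{\bar c}\cH$ equals $f+O(|c|^{q+1})$. Indeed, $\log L_k$ is a Hamiltonian matrix and defines $\cH_2$. Suppose that the two maps agree below degree $n\le q$. Composing $f$ with the inverse of the time-one map gives the identity plus a leading term of degree $n$. This term is a Hamiltonian vector field, because both maps are symplectic to that order. Adding $\cH_{n+1}$ changes it by minus the vector field of $\int_0^1\cH_{n+1}(L_k^tc)\,dt$. This averaging operator is $1+O(k^{-2})$, so $\cH_{n+1}$ can be chosen to cancel the term.

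Equation (\ref{jets}) gives $\cH_3=O(k^{-2})$ and $\cH_4=-\Gamma Q_{\rm eff}+O(k^{-2})$. Now set $c=b/k$, and measure distance by a slow variable $z$ in units of $k^2$ steps of $F$. The Hamiltonian becomes $k^4\cH(b/k)$. By Eq.~(\ref{L1}), it converges with all derivatives on compact sets to
\begin{equation}
\cH_\infty(b)=\sum_\alpha\re(i\mu\bar b_\alpha^2)-\Gamma Q_{\rm eff}(b).
\label{Hinf}
\end{equation}
The limit does not depend on $q$.

\smallskip
{\bf 4. A transverse homoclinic orbit.} The origin is a saddle of $\cH_\infty$ with exponents $\pm|\mu|$. Write $b_\alpha=(I_*I_\alpha)^{1/2}e^{i\varphi_\alpha}$, where $I_*=|\mu|/|\lambda\Gamma|$. After a common shift of the phases and the substitution $z\to\pm|\mu|z$, the equations are $\dot I_\alpha=\partial\hat\cH/\partial\varphi_\alpha$ and $\dot\varphi_\alpha=-\partial\hat\cH/\partial I_\alpha$, with
\[
\hat\cH=\sum_\alpha(I_\alpha^2-I_\alpha\cos2\varphi_\alpha)-\frac2\lambda\sum_{\alpha<\alpha'}I_\alpha I_{\alpha'}\sin^2(\varphi_\alpha-\varphi_{\alpha'}).
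\]
They have the homoclinic solution
\begin{equation}
I_\alpha=\cos2\varphi_\alpha=I(z)\equiv\mathrm{sech}\,2z,\qquad \sin2\varphi_\alpha=-\tanh2z,
\label{sech}
\end{equation}
with all phases equal. The coupling vanishes on this solution. Each of the $M$ components therefore reaches the amplitude that it would reach alone, which is the origin of part (d).

We claim that every bounded solution $\delta b$ of the linearized equations is a multiple of $\dot b$. If $M\ge2$, then $d=2$. Take two indices and put $X=(\delta I_\alpha-\delta I_{\alpha'})/I$ and $Y=I(\delta\varphi_\alpha-\delta\varphi_{\alpha'})$. Linearization about Eq.~(\ref{sech}) gives
\[
\dot X=\Big(4-\frac{32M}{5}\Big)Y,\qquad \dot Y=-2I^2X .
\]
Boundedness of $\delta b$ implies $Y=O(I^{1/2})$. Hence $X$ is bounded, and $XY\to0$ at both ends. But
\[
\frac{d}{dz}(XY)=-\Big(\frac{32M}{5}-4\Big)Y^2-2I^2X^2\le0,
\]
which forces $X=Y=0$. Thus all components of $\delta b$ are equal, as is automatic for $M=1$. They solve the linearization of a planar Hamiltonian system. Their Wronskian with $\dot b$ is constant and tends to zero, which proves the claim.

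The stable and unstable manifolds have dimension $M$ and lie in the zero level of $\cH_\infty$, which has dimension $2M-1$. By the claim, they meet transversally in that level. Compact pieces of these manifolds depend continuously, in $C^1$, on the Hamiltonian. For large $k$, the Hamiltonian $k^4\cH(b/k)$ therefore has a homoclinic orbit $b^{(k)}(z)$ that converges to (\ref{sech}) on bounded intervals. The local stable and unstable manifold estimates are uniform in $k$, and $\sigma<|\mu|$. In the slow variable of Step 3, we obtain
\begin{equation}
|b^{(k)}(z)|\le Ce^{-\sigma|z|},\qquad |b^{(k)}(0)|^2\to MI_* .
\label{hom}
\end{equation}
The constant $C$ is determined by $\cH_\infty$ and $\sigma$. Only the threshold on $k$ depends on $q$.

\smallskip
{\bf 5. An exact pulse.} Given $p\ge1$, put
\[
n_k=\lceil p\,\sigma^{-1}k^2\log k\rceil,\qquad E(n)=k^{-1}e^{-\sigma|n-n_k|/k^2}.
\]
We show that for large $k$ the map $F$ has an orbit $W$ with
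\begin{equation}
\|W(n)\|_{1/k}\le CE(n)\quad(n\ge0),\qquad
\av{|\nabla\Pi W(n_k)|^2}=\frac{MP|S_k|}{|\lambda\Gamma|}+o(1),
\label{pulse}
\end{equation}
where $C$ is independent of $p$.

Let $Z(n)=\Theta\circ\iota\big(k^{-1}b^{(k)}((n-n_k)/k^2)\big)$. By Eqs.~(\ref{inv}) and (\ref{hom}) and the interpolation of $f$,
\[
\|Z(n)\|\le C_0E(n),\qquad \|\tilde F^{-1}(Z(n+1))-Z(n)\|\le C_qE(n)^{q+1}.
\]
By Eq.~(\ref{iso}), $\tilde F^{-1}$ has Lipschitz constant at most $e^{C_1/k^2}$ on the ball of radius $2C_0/k$. For large $k$, neither $C_0$ nor $C_1$ depends on $p$ or $q$. We may therefore choose $q\ge3+p(1+C_1/\sigma)$.

For $0\le n\le n'$, put $Z^{n'}(n)=\tilde F^{\,n-n'}(Z(n'))$. Since $E(l)\le E(n)e^{\sigma(l-n)/k^2}$ for $l\ge n$, downward induction on $n$ gives
\begin{align*}
\|Z^{n'}(n)-Z(n)\|&\le C_q\sum_{l\ge n}e^{C_1(l-n)/k^2}E(l)^{q+1}
\le C_qE(n)\sum_{l\ge0}e^{(C_1+\sigma)l/k^2}E(l)^q\\
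&\le C_q'E(n)\,k^{2-q+p(1+C_1/\sigma)}\le C_q'E(n)/k .
\end{align*}
For large $k$, this keeps all the iterates in the ball and closes the induction. Moreover,
\[
\|Z^{n'+1}(n)-Z^{n'}(n)\|\le C_qe^{C_1n'/k^2}E(n')^{q+1},
\]
which is summable in $n'$. The limit $Z^\infty$ is an orbit of $\tilde F$. Then $W=\Theta^{-1}(Z^\infty)$ is an orbit of $F$, and
\[
W(n)=k^{-1}\sum_\alpha b^{(k)}_\alpha\big((n-n_k)/k^2\big)\,\psi_\alpha+O(E(n)/k).
\]
This proves Eq.~(\ref{pulse}).

\smallskip
{\bf 6. Adding a pulse to a decaying orbit.} We now allow all wave vectors in $\Z^d$. Let $V$ be an orbit with
\begin{equation}
\|V(n)\|_a\le\min(\delta_0/2,\;C_Ve^{-\gamma n})
\label{good}
\end{equation}
for some $a,\gamma,C_V>0$. Fix $M$ and $p$. We show that for large $k$ there is an orbit $V+W+R$ with
\begin{equation}
\|R(n)\|_{1/k}\le C'k^{-p}e^{-\gamma n/4},
\label{glue}
\end{equation}
where $C'$ is independent of $k$. We take $k>1/a$ and again write $\|\cdot\|=\|\cdot\|_{1/k}$.

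Choose $\gamma'\in(\gamma/4,\gamma/2)$ so that no block of $L$ has an eigenvalue of modulus $e^{-\gamma'}$. Consider sequences on $n\ge n_0$ with the norm $\sup_ne^{\gamma'n}\|R(n)\|$. In this space, the equation $R(n+1)-LR(n)=y(n)$ has a bounded linear solution operator. To construct it, note that by Eq.~(\ref{L0}) all but finitely many blocks satisfy $\|L_{|j|}^{-1}\|\le e^{\gamma'/2}$. On these blocks, and on the generalized eigenspaces of the remaining blocks with modulus above $e^{-\gamma'}$, take
\[
R(n)=-\sum_{l\ge n}L^{n-l-1}y(l).
\]
On the other generalized eigenspaces, take $R(n)=\sum_{n_0\le l<n}L^{n-l-1}y(l)$. Both sums are bounded by geometric series. Since $L$ acts on each Fourier coefficient separately, the bound is independent of $k$ and $n_0$.

Put $\mathcal N=F-L$. The sequence $V+W+R$ is an orbit precisely when
\[
R(n+1)-LR(n)=\big[\mathcal N(V+W+R)-\mathcal N(V)-\mathcal N(W)\big](n).
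\]
Because $\mathcal N$ is analytic and vanishes to second order, the right side at $R=0$ has norm at most
\[
C\|V(n)\|\,\|W(n)\|\le Ck^{-p}e^{-(\gamma-\sigma/k^2)n}\le Ck^{-p}e^{-\gamma'n}.
\]
Its Lipschitz constant in $R$ is $O(\|V\|+\|W\|+\|R\|)$. We first choose $n_0$ large, depending only on $V$, and then take $k$ large. The contraction principle gives Eq.~(\ref{glue}) for $n\ge n_0$.

Finally, we continue the orbit back to $n=0$ by $F^{-1}$. It is within $O(k^{-p})$ of $V$ at $n_0$, and so it remains within $O(k^{-p})$ for this fixed number of steps. Since $W(n)=O(k^{-p})$ for $n\le n_0$, Eq.~(\ref{glue}) holds for all $n\ge0$.

\smallskip
{\bf 7. The infinite cascade.} Fix a small $\eta>0$ and start from $V_0=0$. At stage $m\ge1$, apply Step 6 to $V_{m-1}$ with $p=2(m+r)$ and $M=M_m$, where $M_m=1$ if $d=1$ and $M_m=m$ if $d=2$. This gives an orbit $V_m=V_{m-1}+W_m+R_m$. Let $k_m$ be the wavenumber of the new pulse, $N_m=n_{k_m}$ its peak position, and $\Pi_m$ the projection onto its ring.

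If $|n-N_m|\ge N_m/2$, then $E(n)\le k_m^{-1-m-r}$. Put $c_0^2=PS_*/(2|\lambda\Gamma|)$. By Eqs.~(\ref{pulse}) and (\ref{glue}), we can take $k_m$ larger than its predecessors and so large that the following hold.

\smallskip
(i) $\|W_m(n)+R_m(n)\|_{1/k_m}\le2^{-m}\eta$ and $\|R_m(n)\|_{H^{m+r}}\le2^{-m}\eta$ for all $n$.

(ii) $\|W_m(n)\|_{H^{m+r}}\le2^{-m}\eta$ outside the window $|n-N_m|<N_m/2$.

(iii) $\av{|\nabla\Pi_mW_m(N_m)|^2}\ge c_0^2M_m$.

(iv) $\max(k_m,2/T)\le N_m\le k_m^2\log^2k_m$, and $N_m\ge3N_{m-1}$ if $m\geq2$.
\smallskip

For $\eta<\delta_0/2$, the orbit $V_m$ satisfies Eq.~(\ref{good}) with $a=1/k_m$ and a new rate $\gamma>0$. The induction can therefore continue.

By (i), the $V_m$ converge in $\|\cdot\|_0$, uniformly in $n$, to an orbit
\[
w(n)=\sum_{m\ge1}\,[W_m(n)+R_m(n)].
\]
We have $\|w(n)\|_0\le\eta$, and $\|w(n)\|_0\to0$ by dominated convergence. By (iv), the windows are disjoint and do not contain $0$. Hence the series converges in every $H^s$ for each $n$, and $\|w(0)\|_{H^r}\le2\eta$.

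The orbit defines a global solution $u$ of Eq.~(\ref{nls}). Between $nT$ and $(n+1)T$, the norm $\|w\|_0$ grows by at most a fixed factor. The same holds for $\|u\|_{H^s}$, by Gronwall's inequality and the estimate $\||u|^2u\|_{H^s}\le C_s\|u\|_{L^\infty}^2\|u\|_{H^s}$. Thus $u$ is smooth in $x$. For small $\eta$, it satisfies (a) and the required initial bound.

At $t_m=N_mT$, all terms of the series other than $W_m$ have total $H^1$ norm at most $2\eta$. If $\eta\le c_0/4$, then (iii) gives
\[
\av{|\nabla\Pi_mu(t_m)|^2}\ge\tfrac14c_0^2M_m .
\]
This proves (d). It also gives $\|u(t_m)\|_{H^s}\ge c_0k_m^{s-1}/2$. Since $k_m\ge\sqrt{N_m}/\log N_m$ by (iv), part (b) follows.

If $d=1$, then $M_m=1$ at every stage. The constant in Eq.~(\ref{pulse}) is independent of $p$, so $\|W_m(n)\|_{H^1}$ is bounded uniformly in $m$ and $n$. Each $n$ lies in at most one window, and hence the kinetic energy is bounded.

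\smallskip
{\bf 8. Optimality of the exponent.} Let $u$ be any smooth solution on $\T$ with bounded kinetic energy. It is then bounded in $H^1$ and in $L^\infty$. We use an increment argument of the kind introduced in \cite{bourgain96}.

Within a layer, Eq.~(\ref{nls}) is the integrable cubic NLS equation or the free equation. For each integer $s\ge2$, it has a conserved quantity \cite{zs}
\[
\mathcal E_s=\av{|\partial_x^su|^2}+\sum_{n=2}^{s+1}g^{\,n-1}\av{\mathcal M_{s,n}} .
\]
Here $\mathcal M_{s,n}$ is a fixed linear combination of monomials of degree $2n$ in $u$, $\bar u$, and their derivatives, each with $2(s+1-n)$ derivatives in total. After integration by parts, no factor carries more than $s+1-n$ derivatives. The H\"older and Gagliardo-Nirenberg inequalities, followed by interpolation with $H^1$, bound the sum by
\[
C\|u\|_{H^{s-1}}^2\le C\|u\|_{H^s}^{2-2/(s-1)} .
\]
For a large constant $C_2$, the quantity $\mathcal Y=\mathcal E_s+C_2$ is therefore comparable to $1+\|u\|_{H^s}^2$. It is constant within each layer and changes by at most $C\mathcal Y^{1-1/(s-1)}$ at an interface. By concavity, $\mathcal Y^{1/(s-1)}$ increases by at most a constant per interface. Hence $\|u(t)\|_{H^s}\le C(1+t)^{(s-1)/2}$. Interpolation with $H^1$ extends this bound to all real $s>1$. Together with (b), it gives Eq.~(\ref{sharp}) and completes the proof. \hfill$\square$

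{\it Conclusions}. The higher MI bands of a layered Kerr medium have gains of order $k^{-2}$ and saturate at amplitudes of order $k^{-1}$ along the pulses constructed here. We showed that these weak effects combine into an infinite cascade from smooth data arbitrarily close to any plane wave. In one transverse dimension, the cascade attains the largest growth exponent compatible with bounded kinetic energy. In two dimensions, the in-phase components of a ring do not saturate one another, and the kinetic energy is unbounded.

The theorem concerns the lossless paraxial equation in an infinite stack and specially prepared data. The growth occurs along a sequence of distances, and we obtain no rate for the kinetic energy. It remains to determine that rate and whether typical perturbations also cascade.

\end{document}
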